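\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\GG}{\mathbb{G}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ok}{\overline{k}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Mat}{M}

\title[Universality of homogeneous spaces]{Universality of homogeneous spaces over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a function field of positive characteristic. We show that every affine $k$--variety embeds in a homogeneous space of a smooth connected unipotent group which has the same rational points. Over fields such as $\FF_p(x,y)$, every Diophantine problem is also encoded by a homogeneous space of $\SL_n$ with infinitesimal stabilizers. It follows that a homogeneous space can have a $k(\!(t)\!)$--point and no $k$--point, which answers a question of Florence and Gille. It also follows that the existence of rational points on homogeneous spaces is undecidable over every global function field.
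\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

Let $k$ be a field and put $K=k(\!(t)\!)$. Florence and Gille proved that a torsor under an algebraic $k$--group has a $k$--point as soon as it has a $K$--point, and they asked whether this remains true for homogeneous spaces \cite[\S 1]{FG}. The answer is positive over perfect fields, by a theorem of Florence \cite{F}. Over any field it is positive for homogeneous spaces of $\SL_n$ with finite linearly reductive stabilizers, by the valuative criterion of Bresciani and Vistoli \cite{BV}.

We show that the answer is negative in general. The reason is that in characteristic $p$ the rational points of homogeneous spaces are as complicated as those of arbitrary varieties. By a \emph{function field over} $k_1$ we mean a finite extension of a rational function field $k_1(a)$ in one variable.

\begin{theorem}\label{thmA}
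Let $k$ be a function field over a field of characteristic $p>0$, and let $Y$ be an affine $k$--scheme of finite type. There exist a smooth connected unipotent $k$--group $G$, a smooth affine homogeneous space $X$ of $G$ with finite stabilizers, and a closed immersion $Y\hookrightarrow X$ such that $Y(k)=X(k)$.
\end{theorem}

The group in this theorem is wound. When the field of constants is imperfect, one can use $\SL_n$ instead.

\begin{theorem}\label{thmB}
Let $k$ be a function field over a field $k_1$ of characteristic $p>0$ such that $1<[k_1:k_1^p]<\infty$. Let $Y$ be an affine $k$--scheme of finite type. There exist an integer $n$ and a smooth affine homogeneous space $X$ of $\SL_{n,k}$, with infinitesimal geometric stabilizers, such that:
\begin{enumerate}
\item for each field extension $k'/k$, if $Y(k')\neq\emptyset$ then $X(k')\neq\emptyset$;
\item there is an $\SL_n(k)$--invariant surjection $X(k)\to Y(k)$.
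\end{enumerate}
\end{theorem}

This applies to $\FF_p(x,y)$ and to $\overline{\FF}_p(x,y)$. In both theorems $X(k)$ is non-empty if and only if $Y(k)$ is. The following consequences are proved in \S\ref{sec_app}.

\begin{enumerate}
\item[(a)] Over each field as in Theorem \ref{thmA}, some homogeneous space of a smooth connected affine group has a $K$--point and no $k$--point. Over each field as in Theorem \ref{thmB}, this happens for $\SL_n$, so some finite gerbe is neutral over $K$ but not over $k$.
\item[(b)] No algorithm decides whether a homogeneous space of a smooth connected affine group over $\FF_p(x)$ has a rational point. Over $\FF_p(x,y)$ the problem is already undecidable for $\SL_n$.
\item[(c)] A smooth variety with a rational point can be unirational over the separable closure without being unirational.
\end{enumerate}

If non-smooth acting groups are allowed, we can treat every imperfect field: the question of Florence and Gille has a positive answer over such a field exactly when the field is large (Proposition \ref{prop_large}).

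Statement (b) contrasts with the local-global principles over global function fields of Demarche and Harari for reductive groups and stabilizers \cite{DH}, and of {\DJ}onlagi\'c for commutative groups \cite{Do}. Statement (c) contrasts with Rosengarten's theorem that unirationality of algebraic groups descends along separable extensions \cite{R1}. The Lang--Nishimura theorem was known to fail for some non-tame stacks \cite[\S 4]{BV}; by (a) it fails even for gerbes.

The proof of Theorem \ref{thmA} uses a bi-additive map between wound groups without non-zero rational points. Bi-additive maps between wound groups go back to Gabber \cite[B.2.9]{CGP}; ours is obtained by multiplying the defining equations, as in Rosengarten's \cite{R2}. The scarcity of points on wound groups of small dimension goes back to Oesterl\'e \cite{Oe}. The proof of Theorem \ref{thmB} rests on a rigidity property of the Brauer group (Proposition \ref{prop_rigid}): finitely many Brauer classes detect whether an element of $k$ is a $p$--th power.

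Our stabilizers are not smooth, and we make no claim about smooth stabilizers. Note also that Theorem \ref{thmB} does not cover global function fields.

\section{Wound groups with a product}

\subsection{Notations and conventions}\label{subsec_not}
All fields have characteristic $p>0$. A \emph{homogeneous space} of an algebraic $k$--group $G$ is a non-empty $k$--scheme $X$ of finite type on which $G$ acts transitively for the fppf topology. If $G$ and $X$ are smooth, this means that $G(\ok)$ is transitive on $X(\ok)$. We write $\Fr:G\to G^{(p)}$ for the relative Frobenius morphism.

Let $Y$ be an affine $k$--scheme of finite type. We may assume that $Y\subset\Aff^N$ is defined by finitely many equations of the form
\begin{equation}\label{eq_Y}
F_s(x):=x_{i_s}x_{j_s}-\ell_s(x)=0\qquad(s\in\Sigma),
\end{equation}
where each $\ell_s$ has degree $\leq1$. Indeed, after naming monomials by new variables, we are left with equations $x_ix_j=x_l$ and equations $\ell=0$ of degree $\leq 1$. Each of the latter can be replaced by $x_1^2=x'$ and $x_1^2=x'+\ell$, with a new variable $x'$.

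We write $i,j$ for $i_s,j_s$ when $s$ is understood, and $\ell_s^0$ for the linear part of $\ell_s$. For a polynomial $F$, we denote by $F^{(p)}$ the polynomial obtained by raising its coefficients to the $p$--th power.

\subsection{The groups $U_1$ and $U_2$}
Let $k$ be a finite extension of $k_1(a)$, with $a$ transcendental over $k_1$. The compositum $E=k\,\ok_1$ is the function field of a smooth projective curve over $\ok_1$. Put $\delta=[E:\ok_1(a)]$ and fix a power $q$ of $p$ with $q>8\delta$. For $e=1,2$ we define
$$
U_e=\Bigl\{(\xi_0,\dots,\xi_e)\in\GG_a^{e+1}\ \Bigm|\ \xi_0=\sum_{i=0}^e a^{e+i}\xi_i^q\Bigr\},\qquad \mu(\xi)=\xi_e .
$$

\begin{proposition}\label{prop_U}
\begin{enumerate}
\item The group $U_e$ is smooth and connected of dimension $e$, and $\mu:U_e\to\GG_a$ is smooth and surjective.
\item The formula $\xi\xi'=(\xi_0\xi'_0,\ \xi_0\xi'_1+\xi_1\xi'_0,\ \xi_1\xi'_1)$ defines a bi-additive map $U_1\times U_1\to U_2$, and $\mu(\xi\xi')=\mu(\xi)\mu(\xi')$.
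\item We have $U_e(k)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Over $\ok$ the equation reads $\xi_0=\lambda^q$, where $\lambda$ is a linear form independent of $\xi_0$. Hence $U_{e,\ok}\cong\GG_a^e$. The Lie algebra is the hyperplane $\xi_0=0$, so $d\mu$ is surjective.

(2) Multiply the equations of $\xi$ and $\xi'$.

(3) Let $\xi\in U_e(E)$, and let $v$ be a place of $E/\ok_1$ with uniformizer $\pi$. For each non-zero polynomial $f$ of degree $\leq4$ over $\ok_1$ we have $|v(f(a))|\leq4\delta$. Assume that $m=-\min_i v(\xi_i)$ is positive. Write $\pi^m\xi_i=c_i+\epsilon_i$, where the $c_i\in\ok_1$ are not all zero and $v(\epsilon_i)\geq1$. Then
$$
\sum_i a^{e+i}c_i^q=\pi^{qm}\xi_0-\sum_i a^{e+i}\epsilon_i^q .
$$
The left side has valuation $\leq4\delta$. The right side has valuation $\geq\min(q-1,\,q-4\delta)>4\delta$, a contradiction. So the $\xi_i$ have no poles and lie in $\ok_1$. Since $1,a^e,\dots,a^{2e}$ are linearly independent over $\ok_1$, the equation of $U_e$ gives $\xi=0$.
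\end{proof}

\section{The case of unipotent groups}

\subsection{The construction}
We keep the notations of \S 2. Since $k$ is imperfect, we can fix $b\in k\setminus k^p$. Consider the variety
$$
V=\Aff^N\times U_1^N\times U_2^\Sigma\times\Aff^\Sigma
$$
with coordinates $(x,u,w,z)$. We put $y_l=x_l^p+\mu(u_l)$ for $1\le l\le N$, and define $\Phi:V\to\Aff^\Sigma$ by
$$
\Phi_s=z_s^p-b\bigl(F_s^{(p)}(y)+\mu(w_s)\bigr).
$$
Our homogeneous space will be $X=\Phi^{-1}(0)$.

Let $\Theta$ be the subgroup of $\GG_a^N\times U_1^N\times U_1^N\times\GG_a^N$ consisting of the $(g,\gamma,\theta,\varphi)$ such that
\begin{equation}\label{eq_Theta}
g_l^p+\mu(\gamma_l)=\mu(\theta_l),\qquad \varphi_l^p=b\,\mu(\theta_l)\qquad(1\leq l\leq N).
\end{equation}
These equations have independent differentials, so $\Theta$ is smooth. The projection $(\gamma,\theta):\Theta\to U_1^{2N}$ is finite and bijective on $\ok$--points, so $\Theta$ is connected of dimension $2N$.

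Put $\widehat G=\Theta\times U_2^\Sigma\times\GG_a^\Sigma$. An element $\sigma=(g,\gamma,\theta,\varphi;\omega,\psi)$ of $\widehat G$ acts on $V$ by
\begin{equation}\label{eq_action}
\begin{aligned}
x&\mapsto x+g, &\qquad w_s&\mapsto w_s-\theta_iu_j-\theta_ju_i+\omega_s,\\
u&\mapsto u+\gamma, &\qquad z_s&\mapsto z_s+\varphi_ix_j+\varphi_jx_i+\psi_s .
\end{aligned}
\end{equation}
We define the product $\sigma\sigma'$ by adding the components in $\Theta$ and taking
$$
\omega_s+\omega_s'-\theta_i\gamma'_j-\theta_j\gamma'_i,\qquad \psi_s+\psi'_s+\varphi_ig'_j+\varphi_jg'_i
$$
as the remaining components. The correction terms are bi-additive. So $\widehat G$ is a smooth connected unipotent group, and \eqref{eq_action} is a left action.

This action is transitive on $V(\ok)$. Indeed, $g$ and $\gamma$ can be prescribed arbitrarily because $\mu$ is surjective, and $\omega$ and $\psi$ act by translations.

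\begin{lemma}\label{lem_chi}
There is a smooth homomorphism $\chi:\widehat G\to\GG_a^\Sigma$ such that $\Phi\circ\sigma=\Phi+\chi(\sigma)$.
\end{lemma}

\begin{proof}
Put $\eta_l=\mu(\theta_l)$. By \eqref{eq_Theta}, $\sigma$ sends $y$ to $y+\eta$. The three terms occurring in $\Phi_s$ increase as follows:
$$
\begin{array}{lcl}
z_s^p &\text{by}& b(\eta_ix_j^p+\eta_jx_i^p)+\psi_s^p,\\[3pt]
F_s^{(p)}(y) &\text{by}& \eta_iy_j+\eta_jy_i+\eta_i\eta_j-(\ell_s^0)^{(p)}(\eta),\\[3pt]
\mu(w_s) &\text{by}& -\eta_i\mu(u_j)-\eta_j\mu(u_i)+\mu(\omega_s).
\end{array}
$$
Since $y_l-\mu(u_l)=x_l^p$, the function $\Phi_s$ increases by
$$
\chi_s(\sigma)=\psi_s^p-b\bigl(\eta_i\eta_j-(\ell_s^0)^{(p)}(\eta)+\mu(\omega_s)\bigr).
$$
This does not depend on the point of $V$, so $\chi$ is a homomorphism. It is smooth because its restriction to $U_2^\Sigma$ is $-b\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
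The group $G=\ker\chi$ is smooth and unipotent. It maps onto $\Theta$, with kernel $\{\psi_s^p=b\mu(\omega_s)\}$, and this kernel is finite and bijective over $U_2^\Sigma$. So $G$ is connected of dimension $2N+2|\Sigma|$.

The map $\Phi$ is smooth and surjective thanks to the terms $\mu(w_s)$. So $X$ is a smooth affine variety, of the same dimension as $G$. By Lemma \ref{lem_chi}, an element of $\widehat G(\ok)$ which sends a point of $X(\ok)$ to another one lies in $G(\ok)$. Hence $X$ is a homogeneous space of $G$ with finite stabilizers.

The map $x\mapsto(x,0,0,0)$ is a closed immersion $Y\to X$. Let $(x,u,w,z)\in X(k)$. Proposition \ref{prop_U}.(3) gives $u=0$ and $w=0$, so that $z_s^p=bF_s(x)^p$ for each $s$. As $b\notin k^p$, we get $z_s=0$ and $F_s(x)=0$. Thus $X(k)=Y(k)$.
\end{proof}

\begin{example}
A variant gives a counterexample of dimension $4$ to the question of Florence and Gille. Consider
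$$
X=\bigl\{z^p=b\,(x^p\mu(u)+\mu(w)-1)\bigr\}\subset\Aff^1\times U_1\times U_2\times\Aff^1 .
$$
By the same argument, it is homogeneous under the smooth connected unipotent group of the transformations
$$
(x,u,w,z)\mapsto(x+g,\ u+\gamma,\ w-\theta u+\omega,\ z+\varphi x+\psi),
$$
where $g^p=\mu(\theta)$, $\varphi^p=b\mu(\gamma)$ and $\psi^p=b(g^p\mu(\gamma)+\mu(\omega))$. A $k$--point would give $z^p=-b$, which is impossible. On the other hand, $\mu:U_1\to\GG_a$ is \'etale, so some $u\in U_1(k[[t]])$ satisfies $\mu(u)=t^p$. Then $(t^{-1},u,0,0)\in X(K)$.
\end{example}

\subsection{Arbitrary imperfect fields}
A field $k$ is \emph{large} if every $k$--scheme of finite type with a $K$--point has a $k$--point; see \cite[Prop.~1.1]{P} for equivalent definitions.

\begin{proposition}\label{prop_large}
Let $k$ be an imperfect field. The following are equivalent:
\begin{enumerate}
\item every homogeneous space of an affine algebraic $k$--group, not necessarily smooth, which has a $K$--point has a $k$--point;
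\item $k$ is large.
\end{enumerate}
\end{proposition}

\begin{proof}
Clearly (2) implies (1). If $k$ is not large, choose $Y$ as in \eqref{eq_Y} with $Y(K)\neq\emptyset=Y(k)$, and choose $b\in k\setminus k^p$.

The group scheme of the $(g,\varphi,\psi)\in\GG_a^N\times\GG_a^N\times\GG_a^\Sigma$ with $\varphi_l^p=bg_l^p$ acts on the coordinates $(x,z)$ as in \eqref{eq_action}. This action on $\Aff^N\times\Aff^\Sigma$ is fppf transitive. It increases $z_s^p-bF_s(x)^p$ by the constant $\psi_s^p-b(g_ig_j-\ell^0_s(g))^p$. As before, $X=\{z_s^p=bF_s(x)^p\}$ is homogeneous under the subgroup where these constants vanish. It contains $Y$, and $X(k)=Y(k)$. So (1) fails.
\end{proof}

\section{Rigidity in the Brauer group}

\subsection{Weyl algebras}\label{subsec_weyl}
For an $\FF_p$--algebra $R$ and $\alpha,\beta\in R$, let $W_R(\alpha,\beta)$ be the $R$--algebra with generators $P,Q$ and relations
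$$
P^p=\alpha,\qquad Q^p=\beta,\qquad QP-PQ=1 .
$$
It is an Azumaya algebra of degree $p$ \cite{Re}. For $g,g'\in R$, the substitution $P\mapsto P+g$, $Q\mapsto Q+g'$ defines an isomorphism
\begin{equation}\label{eq_transl}
W_R(\alpha+g^p,\beta+g'^p)\xrightarrow{\ \sim\ }W_R(\alpha,\beta),
\end{equation}
and these isomorphisms compose additively in $(g,g')$. The algebra $W_R(\alpha,0)$ acts on $R[P]/(P^p-\alpha)$, with $Q=d/dP$. Hence $W_R(\alpha,\beta)\cong\Mat_p(R)$ whenever $\beta$ is a $p$--th power.

Let $k$ be a field, let $\Omega^\bullet_k$ be its absolute de Rham complex, and let $C$ be the Cartier operator on closed $1$--forms. We use the following theorem of Kato \cite[Th.~9.2.4]{GS}. There is a surjective homomorphism $\Omega^1_k\to\Br(k)[p]$, $\omega\mapsto[\omega]$, which sends $\alpha\dlog\beta$ to the class of the cyclic algebra $[\alpha,\beta)$, and
\begin{equation}\label{eq_kato}
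[\omega]=0\iff \omega=\zeta-C\zeta\ \text{ for some closed form }\zeta .
\end{equation}
In particular, exact forms have trivial class.

In $W_k(\alpha,\beta)$, the element $PQ$ satisfies $(PQ)^p-PQ=\alpha\beta$. If $\beta\neq 0$, conjugation by $Q$ adds $1$ to it. So $W_k(\alpha,\beta)$ has class $[\alpha\,d\beta]$, and this holds for $\beta=0$ as well.

\subsection{Detecting $p$--th powers}
In the rest of this section, $k$ is a function field over $k_1$ with $1<[k_1:k_1^p]<\infty$. Then $[k:k^p]=p^r$ with $r\geq2$.

\begin{proposition}\label{prop_rigid}
There is a finite subset $S_k\subset k$ such that every $y\in k$ satisfying $[c\,dy]=0$ for all $c\in S_k$ lies in $k^p$.
\end{proposition}

Let $\Gamma$ be the regular projective $k_1$--curve with function field $k$. Let $O$ be its local ring at a closed point, $v$ the valuation and $\pi$ a uniformizer. Put $\tau_1=\pi$, and let $\tau_2,\dots,\tau_r$ lift a $p$--basis of the residue field. The ring $O$ is finite over $O^p$, and the monomials $\tau^\alpha$ with $0\leq\alpha_j<p$ form a basis. Moreover
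\begin{equation}\label{eq_val}
v\Bigl(\sum_\alpha f_\alpha^p\tau^\alpha\Bigr)=\min_\alpha v(f_\alpha^p\tau^\alpha)\qquad(f_\alpha\in k).
\end{equation}
The module $\Omega^1_O$ is free on the $d\tau_j$.

Let $\Lambda^1\subset\Omega^1_k$ be the lattice spanned by the $\dlog\tau_j$, and put $\Lambda^2=\wedge^2\Lambda^1$. We have $\Omega^i_O\subset\Lambda^i\subset\pi^{-1}\Omega^i_O$ for $i=1,2$, and $d(\pi^{-\nu}\Lambda^1)\subset\pi^{-\nu}\Lambda^2$. If $\zeta=\sum_{j,\alpha}f_{j,\alpha}^p\tau^\alpha\dlog\tau_j$ is closed, then $C\zeta=\sum_jf_{j,0}\dlog\tau_j$. So \eqref{eq_val} gives, for closed $\zeta$,
\begin{equation}\label{eq_cartier}
\zeta\in\pi^{-\nu}\Lambda^1\ \Longrightarrow\ C\zeta\in\pi^{-\lfloor\nu/p\rfloor}\Lambda^1 .
\end{equation}

We fix $h\in k_1^p\setminus\FF_p$. Then $h-h^p$ is a unit at every point of $\Gamma$, and its differential is zero.

\begin{lemma}\label{lem_local}
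Let $z_1,z_2\in O$ be such that $dz_1,dz_2$ are linearly independent in $\Omega^1_O/\pi\Omega^1_O$. Let $\omega\in\Omega^1_k$ be an exact form such that $[c\,\omega]=0$ for $c=z_1,\,z_2,\,h^pz_1,\,h^pz_2$. Then $\omega\in\Omega^1_O$.
\end{lemma}

\begin{proof}
Assume that $\omega\notin\Omega^1_O$, and let $m\geq1$ be minimal with $\pi^m\omega\in\Omega^1_O$.

We first check that $m\geq2$. Write $\omega=dy$ with $y=\sum_{\alpha\neq0}f_\alpha^p\tau^\alpha$. The coefficient of $\dlog\tau_j$ in $\omega$ is $\sum_\alpha\alpha_jf_\alpha^p\tau^\alpha$. Since $y\notin O$, some term $f_\alpha^p\tau^\alpha$ has negative valuation. If $\alpha_1\neq0$, then \eqref{eq_val} shows that the coefficient of $d\pi$ has valuation $\leq-2$. If $\alpha_1=0$, the valuation of this term is $\leq-p$, and so is that of the coefficient of $d\tau_j$ for any $j$ with $\alpha_j\neq0$.

Let $z$ be $z_1$ or $z_2$. By \eqref{eq_kato}, there are closed forms $\zeta,\zeta'$ with
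$$
z\omega=\zeta-C\zeta,\qquad h^pz\omega=\zeta'-C\zeta' .
$$
The left sides lie in $\pi^{-m}\Lambda^1$. By \eqref{eq_cartier}, $C$ strictly lowers every positive pole order measured with $\Lambda^1$. Hence $\zeta$ and $\zeta'$ lie in $\pi^{-m}\Lambda^1$ too. The closed form
$$
\varepsilon=\zeta'-h^p\zeta=C\zeta'-h^pC\zeta
$$
therefore lies in $\pi^{-\lfloor m/p\rfloor}\Lambda^1$, and $C\varepsilon$ lies in $\pi^{-\lfloor m/p^2\rfloor}\Lambda^1$.

We have $C\varepsilon=C\zeta'-hC\zeta$, so that $\varepsilon-C\varepsilon=(h-h^p)C\zeta$. Applying $d$, we obtain
$$
dz\wedge\omega=-d(C\zeta)=(h-h^p)^{-1}d(C\varepsilon)\ \in\ \pi^{-\lfloor m/p^2\rfloor-1}\,\Omega^2_O .
$$
Since $m\geq2$, we have $\lfloor m/p^2\rfloor+1\leq m-1$. So the class of $\pi^m\omega$ in $\Omega^1_O/\pi\Omega^1_O$ is proportional both to $dz_1$ and to $dz_2$. It is then zero, which contradicts the minimality of $m$.
\end{proof}

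\begin{proof}[Proof of Proposition \ref{prop_rigid}]
The sheaf $\Omega^1_\Gamma$ of absolute differentials is locally free of rank $r$. A pair $z_1,z_2\in k$ with $dz_1\wedge dz_2\neq0$ satisfies the hypothesis of Lemma \ref{lem_local} at all but finitely many closed points, and each remaining point admits such a pair of its own. So there is a finite set $S_0\subset k$ such that every exact form $\omega$ with $[c\,\omega]=0$ for all $c\in S_0$ lies in $H^0(\Gamma,\Omega^1_\Gamma)$.

This space has finite dimension over $k_1$. Fix a closed point, with local ring $O$ and uniformizer $\pi$. There is then an integer $\nu\ge 0$ such that no non-zero global section lies in $\pi^{p\nu}\Omega^1_O$. We take $S_k=S_0\cup\pi^{-p\nu}S_0$.

Assume that $[c\,dy]=0$ for all $c\in S_k$. Then both $dy$ and the exact form $\pi^{-p\nu}dy$ are global sections. Hence $dy=0$, that is, $y\in k^p$.
\end{proof}

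\section{The case of $\SL_n$}

Let $k$ be as in Theorem \ref{thmB} and let $Y$ be given by \eqref{eq_Y}. Proposition \ref{prop_rigid} applies to every finite extension $L$ of $k$, and gives a set $S_L\subset L$. Put $S=S_k$. The $p$--th powers in $S$ impose no condition, so we remove them. We also enlarge $S$ so that it contains elements $z,z'$ with $dz\wedge dz'\neq0$.

\subsection{A system of Azumaya algebras}
We introduce variables $y=(y_{c,l})$ indexed by $I=S\times\{1,\dots,N\}$. The intended values are $y_{c,l}=c\,x_l^p$ with $x\in Y$. We define a finite list of Azumaya algebras $\cA$, each over a ring $L[y]$, where $L$ is a finite extension of $k$ depending on $\cA$.

\smallskip
\noindent\emph{Linear algebras.} Let $(f,\lambda)$ run over the pairs
$$
(c,\ y_{c,l})\qquad\text{and}\qquad(c+c',\ y_{c,l}+y_{c',l}),
$$
where $1\le l\le N$, $c,c'\in S$ and $dc\wedge dc'\neq0$. For each pair, put $L=k(f^{1/p})$ and take the algebras $W_{L[y]}(e,\lambda)$ for all $e\in S_L$.

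\smallskip
\noindent\emph{Quadratic algebras.} For $s\in\Sigma$, write $\ell_s=e_0+\sum_l e_lx_l$. For each $c\in S$, put $L=k$ and take the algebra
$$
W_{k[y]}(y_{c,i},\,y_{z,j})\otimes W_{k[y]}\Bigl(-e_0^pc-\sum_le_l^py_{c,l},\ z\Bigr).
$$

\smallskip
Each entry of these Weyl algebras is an affine form in $y$ whose linear coefficients are $p$--th powers. Let $\GG_a^I$ act on $\Aff^I$ by $y\mapsto y+g^p$. By \eqref{eq_transl}, this action lifts to each $\cA$.

For a field extension $k'/k$, we say that $y\in(k')^I$ is a \emph{solution} if each specialization $\cA(y)$ is a matrix algebra over $L\otimes_kk'$.

\begin{lemma}\label{lem_system}
\begin{enumerate}
\item If $x\in Y(k')$, then $y_{c,l}=c\,x_l^p$ is a solution over $k'$.
\item If $y$ is a solution over $k$, there is a unique $x\in k^N$ such that $y_{c,l}\equiv c\,x_l^p$ modulo $k^p$ for all $(c,l)$. It lies in $Y(k)$.
\end{enumerate}
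\end{lemma}

\begin{proof}
For any $x\in(k')^N$ and $y_{c,l}=c\,x_l^p$, the quadratic algebra indexed by $(s,c)$ has class
\begin{equation}\label{eq_class}
[c\,x_i^px_j^p\,dz]-[c\,\ell_s(x)^p\,dz]=\bigl[c\;d\bigl(F_s(x)^pz\bigr)\bigr].
\end{equation}

(1) The quadratic algebras split by \eqref{eq_class}. In a linear algebra, $\lambda$ takes the value $fx_l^p$, which is a $p$--th power in $L\otimes_kk'$. So it splits too.

(2) For each pair $(f,\lambda)$, Proposition \ref{prop_rigid} applied to $L$ gives $\lambda\in L^p=k^p(f)$. Hence $d\lambda\in k^p(f)\,df$ in $\Omega^1_k$.

Fix $l$. The pairs of the first kind give $dy_{c,l}=\alpha_c\,dc$ with $\alpha_c\in k^p(c)$. If $dc\wedge dc'\neq0$, the pair of the second kind shows that $\alpha_c\,dc+\alpha_{c'}\,dc'$ is proportional to $dc+dc'$. Therefore
$$
\alpha_c=\alpha_{c'}\in k^p(c)\cap k^p(c')=k^p .
$$
For each $c\in S$, the form $dc$ is independent of $dz$ or of $dz'$. So all the $\alpha_c$ are equal to a single element $x_l^p$. This gives the congruences and the uniqueness of $x$.

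By \eqref{eq_transl} we may now assume that $y_{c,l}=c\,x_l^p$. The classes \eqref{eq_class} vanish for all $c\in S$, so $F_s(x)^pz\in k^p$ by Proposition \ref{prop_rigid}. Since $z\notin k^p$, we get $F_s(x)=0$.
\end{proof}

\subsection{A first homogeneous space}
Let $d$ denote the degree of $\cA$, and put
$$
\Pi=\prod_{\cA}R_{L/k}(\PGL_d),\quad G_0=\GG_a^I\times\Pi,\quad G_1=\GG_a^I\times\prod_{\cA}R_{L/k}(\GL_d),
$$
where $R_{L/k}$ is the Weil restriction. These groups are smooth, connected and affine. There is a central extension
$$
1\to D\to G_1\to G_0\to1,\qquad D=\prod_{\cA}R_{L/k}(\GG_m).
$$

Let $Z$ be the $k$--scheme whose points with values in a $k$--algebra $R$ consist of an element $y\in R^I$ and, for each $\cA$, an isomorphism $\cA(y)\cong\Mat_d(L\otimes_kR)$. It is a $\Pi$--torsor over $\Aff^I$, hence smooth and affine. The action of $\GG_a^I$ on the algebras gives an action on $Z$ which commutes with that of $\Pi$. So $Z$ is a homogeneous space of $G_0$, and its geometric stabilizers project isomorphically onto $\alpha_p^I\subset\GG_a^I$.

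Lemma \ref{lem_system} now says the following.
\begin{enumerate}
\item[(Z1)] If $Y(k')\neq\emptyset$, then $Z(k')\neq\emptyset$.
\item[(Z2)] There is a $G_0(k)$--invariant surjection $Z(k)\to Y(k)$.
\end{enumerate}

\subsection{Change of group}
The group $G_1$ has no non-trivial torsors over fields, but its stabilizers on $Z$ contain $D$. We remove $D$ with the help of Frobenius.

\begin{lemma}\label{lem_rho}
There is a $k$--morphism $\rho:Z\to G_0^{(p)}$ such that $\rho(g\cdot\zeta)=\Fr(g)\rho(\zeta)$ for $g\in G_0$ and $\zeta\in Z$.
\end{lemma}

\begin{proof}
Let $T$ be the fppf quotient of $Z$ by the Frobenius kernel of $G_0$. The geometric stabilizers are isomorphic to $\alpha_p^I$, so they lie in this kernel. Hence $T$ is a torsor under $G_0^{(p)}$, and it suffices to show that $T(k)\neq\emptyset$.

Let $Z_0$ be the fibre of $Z$ over $y=0$, a $\Pi$--torsor. The map $Z_0\to T$ factors through the quotient of $Z_0$ by the Frobenius kernel of $\Pi$, which is $Z_0^{(p)}$. At $y=0$, the second entry of each of our Weyl algebras is $0$ or $z$, hence is a $p$--th power in $k^{1/p}$. So $Z_0^{(p)}(k)=Z_0(k^{1/p})$ is non-empty.
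\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Using $\rho$, we form
$$
Z_1=Z\times_{G_0^{(p)}}G_1^{(p)} .
$$
We let $G_1$ act on the first factor through $G_0$, and on the second by left translation through $\Fr$.

The projection $Z_1\to Z$ is a torsor under $D^{(p)}$. This group is the Weil restriction of $\GG_m$ from a finite $k$--algebra, so it has no non-trivial torsors over fields. Hence $Z_1(k')\to Z(k')$ is onto for each field $k'\supset k$.

The group $G_1(\ok)$ is transitive on $Z(\ok)$. The subgroup $D$ acts on the fibres of $Z_1\to Z$ through the surjection $\Fr:D\to D^{(p)}$. So the smooth variety $Z_1$ is a homogeneous space of $G_1$. Its geometric stabilizers lie in the Frobenius kernel of $G_1$, and so are infinitesimal.

Choose an embedding $G_1\subset\SL_n$, and let $X$ be the contracted product $\SL_n\wedge^{G_1}Z_1$. Over a finite extension of $k$ it is the quotient of $\SL_n$ by an infinitesimal subgroup. By descent, $X$ is a smooth affine $k$--variety. It is a homogeneous space of $\SL_n$ with infinitesimal geometric stabilizers.

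The quotient stacks $[X/\SL_n]$ and $[Z_1/G_1]$ are isomorphic. Since $H^1(k',\SL_n)=1$ and $H^1(k',G_1)=1$, we obtain
$$
X(k')/\SL_n(k')=Z_1(k')/G_1(k')
$$
for each field $k'\supset k$. Assertions (1) and (2) now follow from (Z1) and (Z2).
\end{proof}

\section{Applications}\label{sec_app}

\subsection{Points over Laurent series}

\begin{corollary}\label{cor_FG}
\begin{enumerate}
\item Let $k$ be as in Theorem \ref{thmA}. There is a smooth homogeneous space $X$ of a smooth connected unipotent $k$--group with $X(K)\neq\emptyset$ and $X(k)=\emptyset$.
\item Let $k$ be as in Theorem \ref{thmB}. There is such an $X$ which is homogeneous under some $\SL_n$, with infinitesimal geometric stabilizers. The finite gerbe $[X/\SL_n]$ is neutral over $K$ and is not neutral over $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
The affine curve $Y=U_1\setminus\{0\}$ has no $k$--point, by Proposition \ref{prop_U}. It has a $K$--point, because $U_1$ is a smooth curve with a $k$--point. We apply Theorems \ref{thmA} and \ref{thmB} to $Y$. As $\SL_n$ has no non-trivial torsors over fields, the gerbe is neutral over a field exactly when $X$ has a point there.
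\end{proof}

\subsection{Hilbert's tenth problem}
Let $k$ be an infinite finitely generated field of characteristic $p$. No algorithm decides whether a system of polynomial equations over $k$ has a solution in $k$. This is due to Pheidas and Videla for $\FF_q(x)$, and the general case is contained in \cite[Th.~1.1]{ES}.

\begin{corollary}\label{cor_H10}
Let $k$ be an infinite finitely generated field of characteristic $p$.
\begin{enumerate}
\item No algorithm decides whether a smooth affine homogeneous space of a smooth connected unipotent $k$--group has a $k$--point.
\item If $k$ has transcendence degree $\geq2$ over $\FF_p$, no algorithm decides whether a homogeneous space of $\SL_n$ with infinitesimal geometric stabilizers has a $k$--point, where $n$ is part of the input.
\end{enumerate}
\end{corollary}

\begin{proof}
The field $k$ is a function field over a finitely generated field $k_1$. In case (2) we have $1<[k_1:k_1^p]<\infty$. So it suffices to see that $X$, the group and the action can be computed from equations of $Y$.

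The reduction to \eqref{eq_Y} is effective. In Theorem \ref{thmA}, everything is then given by explicit formulas. In Theorem \ref{thmB}, the finitely many sets $S_L$ which are used depend only on $k$, and $Z$ and $G_1$ are explicit once these are fixed. It remains to find $\rho$ and $X$.

Any morphism $\rho$ satisfying the identity of Lemma \ref{lem_rho} will do. For $X$, we need an affine $\SL_n$--variety with a smooth surjective equivariant morphism $\SL_n\times Z_1\to X$ which is a $G_1$--torsor. These conditions on a candidate can be checked with Gr\"obner bases. Since suitable candidates exist, we find them by enumeration.
\end{proof}

\subsection{Unirationality}

\begin{corollary}
Let $k$ be as in Theorem \ref{thmB}. There is a smooth geometrically integral $k$--variety $V$ with $V(k)\neq\emptyset$ which is unirational over the separable closure $k_s$, but whose $k$--points are not Zariski dense. In particular, $V$ is not unirational over $k$.
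\end{corollary}

\begin{proof}
Let $X\subset\Aff^m$ be as in Corollary \ref{cor_FG}.(2), and let $x\in X(K)$. Put $R=k[t]_{(t)}$. After multiplying the coordinates by a power of $t$, we obtain an affine $R$--model of $X_{k(t)}$ on which $x$ is a $k[[t]]$--point. By N\'eron's smoothening process \cite[3.6, Prop.~4]{BLR}, there is a smooth $R$--model of $X_{k(t)}$ with a $k[[t]]$--point. Its special fibre has a $k$--point.

Spreading this model out over an open subset of $\Aff^1$ containing $0$, we get a smooth $k$--variety $V$, birational to $X\times\Aff^1$, with $V(k)\neq\emptyset$. Since $X(k)=\emptyset$, the set $V(k)$ is not dense. Since $X$ is smooth, it has a $k_s$--point. So $X_{k_s}$ is dominated by $\SL_{n,k_s}$, and $V_{k_s}$ is unirational.
\end{proof}

\end{document}
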